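\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\co}{\mathbb{C}}
\newcommand{\cp}{\mathbb{CP}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\NNN}{\mathcal{N}}
\newcommand{\w}{\bar w}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rp}{Re}
\DeclareMathOperator{\ip}{Im}
\DeclareMathOperator{\supp}{supp}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Self-intersection of laminar currents]{Disjoint solutions of
nonlinear Cauchy-Riemann equations and the self-intersection of
uniformly laminar currents}
\author{Claude}
\date{Autonomous unpublished manuscript}
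\subjclass[2020]{32U40; 30G20, 32Q65, 37F75, 57R30}

\begin{document}

\begin{abstract}
We prove that a foliation cycle without atoms, carried by a lamination
by pseudoholomorphic curves in a closed almost complex $4$-manifold,
has self-intersection number zero. Nothing is assumed about the
transverse regularity of the lamination or the energy of the measure.
In particular, the complex projective plane carries no non-zero
diffuse closed uniformly laminar current, which answers a question of
Dujardin.
\end{abstract}

\maketitle

\section{Introduction}

In suitable local coordinates, an embedded pseudoholomorphic curve in
an almost complex $4$-manifold is the graph $\zeta=f(w)$ of a solution
of
\begin{equation}\label{eqCR}
 \frac{\partial f}{\partial\w}+\beta_1(f,w)\frac{\partial f}{\partial w}
 =\beta_2(f,w).
\end{equation}
Our subject is the closed currents that are locally averages
$T=\int[P_a]\,d\mu(a)$ of pairwise disjoint graphs $P_a$ of this kind.
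They are called foliation cycles, or uniformly laminar currents, and
they are said to be diffuse when $\mu$ has no atoms. Because the
graphs do not meet, one expects the cohomology class of a diffuse $T$
to satisfy
\begin{equation}\label{eqzero}
 \{T\}\cdot\{T\}=0.
\end{equation}
On K\"ahler surfaces this is known when the holonomy is Lipschitz, or
when pluripotential theory gives a meaning to $T\wedge T$ (see Remark
\ref{remhist}). Neither condition is automatic. In his 2022 ICM
survey, Dujardin recorded as open the question whether $\cp^2$, where
(\ref{eqzero}) is impossible for $T\ne0$, carries a diffuse closed
uniformly laminar current (\cite{d2} Question 1.4). We prove
(\ref{eqzero}) with no additional hypothesis, for every smooth almost
complex structure on a closed $4$-manifold. So the answer is no.

Section \ref{sec2} starts from the method of Coffman, Pan and Zhang
\cite{cpz}. A nonlinear Cauchy-Riemann equation is read as a linear
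one with a merely bounded coefficient, and the solution is factored
into a holomorphic function and the exponential of a Cauchy transform.
We apply this to the ratio $(f_a-f_b)/(f_c-f_b)$ of differences of
three disjoint solutions of (\ref{eqCR}). The resulting estimates,
Corollary \ref{corthree}, hold however close the solutions are to each
other. The Examples in Section \ref{sec3} show why one cannot work
with the individual differences, or with pointwise bounds for
derivatives.

Section \ref{sec4} contains the main result, Theorem \ref{thmmain}.
Formally, (\ref{eqzero}) is Green's Theorem applied on each plaque to
a local primitive of $T$, but the integral defining that primitive may
diverge on every plaque. The new step is to truncate it by discarding
the nearest plaques up to a fixed total \emph{mass}, rather than up to
a fixed distance. By Section \ref{sec2}, this truncation is almost
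independent of the chart. Section \ref{sec5} draws the consequences
for $\cp^2$.

\section{Disjoint solutions of Cauchy-Riemann equations}\label{sec2}

\begin{notation}
Let $D_r=\{w\in\co:|w|<r\}$. The Cauchy and Beurling transforms are
denoted by $\cc$ and $\SSS$. The letter $C$ stands for positive
constants that may change from line to line.
\end{notation}

We need three classical facts: the mapping properties of $\cc$ and
$\SSS$ (\cite{aim} Chapter 4), the Sto\"\i low factorization
(\cite{aim} \S5.5), and Mori's Theorem (\cite{a} Chapter III).

\begin{prop}\label{propqc}\
\begin{enumerate}
\item Let $2<p<\infty$, and let $h\in L^p(\co)$ vanish outside $D_2$.
Then $\cc h\in W^{1,p}_{loc}(\co)$, $(\cc h)_{\w}=h$,
$(\cc h)_w=\SSS h$, and the $C^{0,1-2/p}(D_2)$ norm of $\cc h$ is at
most $C_p\|h\|_p$. The operator $\SSS$ is bounded on $L^p(\co)$, and
its norm tends to $1$ as $p\to2$.
\item If $v\in W^{1,2}_{loc}(D_2)$ is continuous and
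$|v_{\w}|\le\frac12|v_w|$ almost everywhere, then $v=\sigma\circ\phi$,
where $\sigma$ is holomorphic and $\phi:D_2\to D_2$ is a
$3$-quasiconformal homeomorphism with $\phi(0)=0$.
\item All such $\phi$ and their inverses satisfy one uniform H\"older
condition on $D_2$. \qed
\end{enumerate}
\end{prop}

\begin{thm}\label{thmschottky}
Let $q:D_2\to\co\setminus\{0,1\}$ be a $C^1$ solution of
\begin{equation}\label{eqq}
 q_{\w}+\beta(w)q_w=g(w)q,
\end{equation}
where $\beta$ and $g$ are measurable, $|\beta|\le\frac12$, and
$|g|\le K$. Let $L\ge1$. There is a constant $C$, depending only on
$K$ and $L$, with these properties.
\begin{enumerate}
\item If $|q|\le L$ at some point of $\overline D_1$, then $|q|\le C$
on $\overline D_1$.
\item If $L^{-1}\le|q|\le L$ at some point of $\overline D_1$, then
$\int_{D_1}|dq/q|^2\le C$.
\end{enumerate}
\end{thm}

\begin{proof}
Extend $\beta$ and $g$ by zero, and fix $p>2$ so that $\SSS$ has norm
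at most $\frac32$ on $L^p(\co)$. The Neumann series gives a solution
$h$ of $h+\beta\SSS h=g$, with $\|h\|_p\le4\|g\|_p$, and $h$ vanishes
outside $D_2$. The function $V=\cc h$ satisfies $V_{\w}+\beta V_w=g$
and
\begin{equation}\label{eqV}
 \|V\|_{C^{0,1-2/p}(D_2)}+\|dV\|_{L^2(D_2)}\le CK.
\end{equation}
By the weak chain and product rules, $v=qe^{-V}$ is in
$W^{1,p}_{loc}(D_2)$ and satisfies $v_{\w}+\beta v_w=0$. Proposition
\ref{propqc} gives
\begin{equation}\label{eqfactor}
 q=e^V\cdot(\sigma\circ\phi).
\end{equation}
The holomorphic function $\sigma$ has no zeros. Since $q\ne1$, it also
differs at every point from $\tau=\exp(-V\circ\phi^{-1})$. For fixed
$K$, the functions $\tau$ are equicontinuous, and uniformly bounded
away from $0$ and $\infty$.

We claim that the functions $\sigma$ arising for a fixed $K$ form a
normal family of maps to the Riemann sphere. Otherwise, Zalcman's
Lemma \cite{z} gives such functions $\sigma_n$, points $z_n$
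converging in $D_2$, and numbers $r_n\to0^+$, so that
$\sigma_n(z_n+r_nz)$ converges locally uniformly to a non-constant
meromorphic function $G$ on $\co$. By Hurwitz's Theorem, $G$ omits $0$
and $\infty$. Along a subsequence, $\tau_n(z_n+r_nz)$ converges
locally uniformly to a constant $\tau_*\in\co\setminus\{0\}$. By
Picard's Theorem, $G-\tau_*$ has a zero, and so it has positive
winding number on a small circle about that zero. For large $n$, the
continuous function $(\sigma_n-\tau_n)(z_n+r_nz)$ has the same winding
number, so it vanishes inside the circle. This contradiction proves
the claim.

By the H\"older condition on $\phi^{-1}$, there is an absolute
constant $s<2$ with $\phi(\overline D_1)\subseteq\overline D_s$. Fix
$s'\in(s,2)$. A limit of functions $\sigma$ is either holomorphic or
identically $\infty$. So normality implies that a bound for $|\sigma|$
at one point of $\overline D_s$ gives a uniform bound on
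$\overline D_{s'}$, and likewise for $|1/\sigma|$. Together with
(\ref{eqV}) and (\ref{eqfactor}), this proves (1).

Under the hypothesis of (2), both $\sigma$ and $1/\sigma$ are bounded
on $\overline D_{s'}$, so $|\sigma'/\sigma|\le C$ on $\overline D_s$.
Then $|dq/q|\le|dV|+C|d\phi|$ on $D_1$. The integral of $|d\phi|^2$ is
bounded, because $|d\phi|^2$ is at most a fixed multiple of the
Jacobian of $\phi$. Now (2) follows from (\ref{eqV}).
\end{proof}

\begin{rem}
For $\beta=0$, (\ref{eqq}) is one of the separable equations of
\cite{cpz}, and (\ref{eqfactor}) is the factorization in the Proof of
Corollary 2.8 there. It is a form of the similarity principle, which
for general $\beta$ goes back to Bers and Nirenberg \cite{bn}.
Normality criteria in which the omitted values are replaced by
continuous functions are due to Bargmann, Bonk, Hinkkanen and Martin
\cite{bbhm}. For $\beta=g=0$, Theorem \ref{thmschottky} reduces to
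Schottky's Theorem, and part (1) of the next Corollary is the
quasisymmetry of holomorphic motions found by Ma\~n\'e, Sad and
Sullivan \cite{mss}. That case suffices for integrable complex
structures.
\end{rem}

\begin{cor}\label{corthree}
Let $\beta_1$, $\beta_2$ be Lipschitz functions on $D_r\times D_2$,
with $|\beta_1|\le\frac12$. Let $f_a:D_2\to D_r$, $a\in\AAA$, be $C^1$
solutions of {\rm(\ref{eqCR})} with pairwise disjoint graphs and
uniformly bounded first derivatives. For $a,c\in\AAA\setminus\{b\}$,
the following hold, with constants independent of $a$, $b$, $c$.
\begin{enumerate}
\item If $|f_a(0)-f_b(0)|\le|f_c(0)-f_b(0)|$, then
$|f_a-f_b|\le C|f_c-f_b|$ on $\overline D_1$.
\item If $L^{-1}\le|f_a-f_b|/|f_c-f_b|\le L$ at some point of
$\overline D_1$, then
$$\int_{D_1}\big|d\arg(f_a-f_b)-d\arg(f_c-f_b)\big|\le C(L).$$
\end{enumerate}
\end{cor}

\begin{proof}
We may assume $a\ne c$. Put $\beta(w)=\beta_1(f_b(w),w)$. Subtracting
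the equations for $f_a$ and $f_b$ gives
\begin{align*}
 (f_a-f_b)_{\w}+\beta\,(f_a-f_b)_w
 ={}&\beta_2(f_a,w)-\beta_2(f_b,w)\\
 &-\big(\beta_1(f_a,w)-\beta_1(f_b,w)\big)(f_a)_w.
\end{align*}
The right side equals $g_{ab}\cdot(f_a-f_b)$, where $g_{ab}$ is
bounded independently of $a$ and $b$. So $q=(f_a-f_b)/(f_c-f_b)$
solves (\ref{eqq}) with $g=g_{ab}-g_{cb}$. It is finite and omits $0$
and $1$, because the three graphs are disjoint. Apply Theorem
\ref{thmschottky} and, for (2), the Cauchy-Schwarz inequality.
\end{proof}

\section{Examples at the limits of the estimates}\label{sec3}

The first Example shows that the two terms in the integrand of
Corollary \ref{corthree} can be very large separately, even for
holomorphic graphs. It also explains the choice of truncation in
Section \ref{sec4}.

\begin{example}\label{exmass}
Let $\AAA$ be the set of sequences $a=(a_1,a_2,\ldots)$ of $0$'s and
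$1$'s, with the fair coin-tossing measure $\mu$. For $w\in D_2$, put
$$f_a(w)=\sum_{n=1}^\infty a_n\exp\big(-2^n(3+w)\big).$$
If $a$ and $b$ first differ in the $n^{th}$ place, then
$$f_a-f_b=\pm\exp\big(-2^n(3+w)\big)\cdot(1+\eta),\qquad
|\eta|\le2e^{-2^n}<\tfrac12.$$
So the graphs are disjoint. The holonomy from $w=1$ to $w=-1$ turns a
distance $s$ into a distance comparable to $\sqrt s$, so it is not
Lipschitz. On $\overline D_1$,
\begin{equation}\label{eqex}
 d\arg(f_a-f_b)=-2^n\,d\ip w+O\big(e^{-2^n}\big).
\end{equation}
For fixed $b$, the set of $a$ with first difference in place $n$ has
measure $2^{-n}$. Hence the potential
$\int\log|\zeta-f_a(w)|\,d\mu(a)$ is $-\infty$ on every graph, and the
integral of (\ref{eqex}) with respect to $a$ diverges.

Suppose we make it converge by discarding the graphs within distance
$\exp(-3\cdot2^N)$ of the graph of $f_b$, with $N$ large. If distance
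is measured over $w=1$, this discards $n\ge N$. If it is measured over
$w=-1$, it discards $n\ge N+1$. The difference of the two truncated
integrals tends to $\pm\,d\ip w$ as $N\to\infty$, and not to $0$. On
the other hand, discarding the nearest graphs of total mass $2^{-N}$
removes exactly $n\ge N+1$, wherever distance is measured.
\end{example}

\begin{example}
The integral bound in Theorem \ref{thmschottky} cannot be replaced by
a pointwise one. Example 3.3 of \cite{cpz} constructs $C^1$ functions
$V_t$, supported in $D_1$, such that $|V_t|\le e^{-1/2}$ and
$(V_t)_{\w}$ is bounded independently of $t$, while
$\sup|(V_t)_w|\to\infty$ as $t\to0^+$. The functions $q=-e^{V_t}$
satisfy the hypotheses of part (2) with fixed $K$ and $L$, but
$dq/q=dV_t$ is not uniformly bounded. For this reason the error terms
in Section \ref{sec4} are estimated in $L^1$.
\end{example}

\section{Foliation cycles in almost complex $4$-manifolds}\label{sec4}

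Let $(M,J)$ be a closed $4$-manifold with a smooth almost complex
structure, oriented by $J$. Fix a Hermitian metric on $M$.

\begin{notation}
A \emph{lamination} is a non-empty compact set $\Lambda\subseteq M$
covered by charts of the following kind. A chart is a homeomorphism
$\Phi$ from $D_1\times\mathcal T$ onto a relatively open subset of
$\Lambda$, where $\mathcal T$ is a locally compact metric space and
each $\Phi(\cdot,t)$ is a $J$-holomorphic embedding. The image of
$\Phi(\cdot,t)$ is the \emph{plaque} with label $t$. Changes of chart
are required to have the local form $(z,t)\mapsto(z'(z,t),t'(t))$, so
that the plaques fit together into leaves.

An \emph{invariant measure} is a family of positive Radon measures
$\mu$ on the spaces $\mathcal T$, preserved by the maps $t\mapsto t'$.
Integration over the plaques and then with respect to $\mu$ defines a
closed current $T$, called a \emph{foliation cycle} (\cite{su}). It is
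\emph{diffuse} if $\mu$ has no atoms. The same double integral defines
$\langle T,\eta\rangle$ for any bounded Borel $2$-form $\eta$ along
the leaves. Currents are regarded as forms with distribution
coefficients, and $\{T\}\in H^2(M,\mathbb R)$ is the class of $T$.
\end{notation}

\subsection{Flow boxes in normal coordinates}

\

The next Proposition collects two standard facts. See \cite{sik}, and
\cite{cpz} \S5.1 for formula (\ref{eqT01}).

\begin{prop}\label{propnormal}\
\begin{enumerate}
\item Given $p\in M$ and a complex line $\ell\subseteq T_pM$, there
are smooth coordinates $(\zeta,w)$ centered at $p$ in which the maps
$\zeta\mapsto(\zeta,c)$ are $J$-holomorphic, $\{w=0\}$ is tangent to
$\ell$, and
\begin{equation}\label{eqT01}
 T^{0,1}=\operatorname{span}_{\co}\left\{
 \frac{\partial}{\partial\bar\zeta},\
 \frac{\partial}{\partial\w}+\beta_1\frac{\partial}{\partial w}
 +\beta_2\frac{\partial}{\partial\zeta}\right\},
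\end{equation}
where $\beta_1$ and $\beta_2$ are smooth and vanish at $p$.
\item A locally uniformly convergent sequence of $J$-holomorphic maps
$D_1\to M$ converges, with all derivatives, on compact subsets. \qed
\end{enumerate}
\end{prop}

\begin{lem}\label{lembox}
For each $p\in\Lambda$ there are coordinates
$(\zeta,w)\in D_r\times D_2$ centered at $p$, an open neighborhood
$U\subseteq D_r\times D_1$ of $p$, and a compact set $\AAA$ of labels,
such that:
\begin{enumerate}
\item The plaque with label $a\in\AAA$ contains the graph $P_a$ of a
function $f_a:D_2\to D_r$. The function $f_a(w)$ and each of its
derivatives in $w$, $\w$ are bounded and continuous on
$\AAA\times D_2$.
\item The graphs $P_a$ cover $\Lambda\cap U$. In particular, every
foliation cycle has the form $\int_{\AAA}[P_a]\,d\mu(a)$ on $U$.
\item The differential of $F_a=\zeta-f_a(w)$ is complex linear with
respect to $J$ at the points of $P_a$.
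\item The family $\{f_a\}$ satisfies the hypotheses of Corollary
{\rm\ref{corthree}}.
\end{enumerate}
\end{lem}

\begin{proof}
Use Proposition \ref{propnormal} with $\ell$ transverse to the plaque
through $p$, on a bidisk small enough that $|\beta_1|\le\frac12$. The
maps $\Phi(\cdot,t)$ depend continuously on $t$ together with all
their derivatives. So the Inverse Function Theorem gives (1), for a
small compact neighborhood $\AAA$ of the label of $p$, after a real
dilation of $w$. The dilation preserves the form of (\ref{eqT01}) and
the bound on $\beta_1$. The union of the graphs is a neighborhood of
$p$ in $\Lambda$, which gives (2).

At a point of $P_a$, the tangent space of $M$ is the direct sum of two
complex lines, tangent to $P_a$ and to $\{w=\text{const}\}$. The
differential $dF_a$ vanishes on the first, and on the second it equals
$d\zeta$, which is complex linear there. This proves (3). It follows
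that $dF_a$ annihilates the second vector in (\ref{eqT01}) along
$P_a$. That is Equation (\ref{eqCR}), so (4) holds.
\end{proof}

We call $U$, together with these data, a \emph{box}.

\subsection{Local primitives}

\

Let $T\ne0$ be a diffuse foliation cycle. Cover $\supp T$ by boxes
$U_1,\ldots,U_m$ centered at points of $\supp T$. The objects
belonging to $U_i$ are written $\AAA_i$, $\mu_i$, $f^i_a$, $P^i_a$,
$F^i_a$. Note that $\mu_i(\AAA_i)>0$. On $U_i$, define
$$\theta^i_a=\frac1{2\pi}\,d\arg F^i_a,\qquad
A_i=\int_{\AAA_i}\theta^i_a\,d\mu_i(a).$$
Since $|\theta^i_a|\le C/|F^i_a|$, these $1$-forms are locally
integrable. Using $(F^i_a,w)$ as coordinates shows that
$d\theta^i_a=[P^i_a]$, so $dA_i=T$ on $U_i$. To cover the rest of $M$,
put $U_0=M\setminus\supp T$ and $A_0=0$.

By Example \ref{exmass}, $A_i$ need not have a restriction to any
plaque. The differences $A_i-A_j$ are better behaved.

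\begin{lem}\label{lemoverlap}
Let $i,j\ge1$ and $p\in\Lambda\cap U_i\cap U_j$. There are a
neighborhood $W$ of $p$, an open set of labels $\NNN$, identified with
a subset of both $\AAA_i$ and $\AAA_j$ by the change of chart, and a
constant $C_0\ge1$, such that:
\begin{enumerate}
\item The measures $\mu_i$ and $\mu_j$ agree on $\NNN$.
\item For $a\in\NNN$, the graphs $P^i_a$ and $P^j_a$ agree in $W$, and
on the rest of $W$,
$$C_0^{-1}\le|F^i_a/F^j_a|\le C_0,\qquad
|\theta^i_a-\theta^j_a|\le C_0.$$
\item For $l\in\{i,j\}$ and $a\in\AAA_l\setminus\NNN$, we have
$|F^l_a|\ge C_0^{-1}$ on $W$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $\NNN$ to be a small neighborhood of the label of $p$. Then (1)
is the invariance of the measure. For $a\in\NNN$, use $u=F^j_a$ and
the function $w$ of the $j^{th}$ box as coordinates near $p$. The
function $F^i_a$ vanishes on $\{u=0\}$. At those points, $dF^i_a$ and
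$du$ are non-zero complex linear forms with the same kernel, by Lemma
\ref{lembox}. So $dF^i_a=\lambda_a(w)\,du$ there, with no $d\bar u$
term, and Taylor's formula gives
$$F^i_a=\lambda_a(w)u+R_a,\qquad |R_a|\le C|u|^2,\qquad
|dR_a|\le C|u|.$$
Near $p$, the quantities $\lambda_a$, $1/\lambda_a$, $d\lambda_a$ and
$C$ are bounded uniformly in $a\in\NNN$. Shrinking $\NNN$ and $W$
makes $|u|$ as small as we wish. Then
$F^i_a/F^j_a=\lambda_a+R_a/u$ is bounded above and below and has
bounded differential where $u\ne0$, which proves (2). The sets
$\AAA_l\setminus\NNN$ are compact and their graphs miss $p$, so (3)
holds after shrinking $W$ again.
\end{proof}

\begin{lem}\label{lemcont}
For $0\le i,j\le m$, the form $A_i-A_j$ agrees almost everywhere on
$U_i\cap U_j$ with a continuous form $B_{ij}$.
\end{lem}

\begin{proof}
If $a\in\supp\mu_i$, then $P^i_a\cap U_i\subseteq\supp T$. So each
$A_i$ is continuous off $\supp T$, and it remains to consider the
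situation of Lemma \ref{lemoverlap}. Write $\mu$ for the common
measure on $\NNN$. Almost everywhere on $W$, $A_i-A_j$ equals
\begin{equation}\label{eqB}
 B_{ij}=\int_{\NNN}(\theta^i_a-\theta^j_a)\,d\mu
 +\int_{\AAA_i\setminus\NNN}\theta^i_a\,d\mu_i
 -\int_{\AAA_j\setminus\NNN}\theta^j_a\,d\mu_j.
\end{equation}
The three integrands are uniformly bounded. At a given point of $W$,
they are defined and continuous for all but at most one label $a$.
Since $\mu$ has no atoms, dominated convergence shows that (\ref{eqB})
is defined and continuous at every point of $W$.
\end{proof}

Let $\{\chi_i\}$ be a smooth partition of unity on $M$ with
$\supp\chi_i\subseteq U_i$, and define the continuous $2$-form
\begin{equation}\label{eqTheta}
 \Theta=\sum_{i,j}\chi_i\,d\chi_j\wedge B_{ij}.
\end{equation}
Because $\sum d\chi_j=0$, we have, as currents,
$$\Theta=-\sum_jd\chi_j\wedge A_j=T-d\Big(\sum_j\chi_jA_j\Big).$$
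So $\Theta$ is closed and represents $\{T\}$. Regularization (for
instance by the heat semigroup) makes $\Theta$ a uniform limit of
smooth closed forms in the same class. It follows that for every
foliation cycle $S$,
\begin{equation}\label{eqpair}
 \{S\}\cdot\{T\}=\langle S,\Theta\rangle.
\end{equation}

\subsection{Truncation by mass}

\

Fix $\eps$ with $0<\eps<\min_{i\ge1}\mu_i(\AAA_i)$. For $i\ge1$ and
$a,b\in\AAA_i$, put $\delta_i(a,b)=|f^i_a(0)-f^i_b(0)|$, and let
$$\rho_i(b)=\min\big\{r\ge0:\ \mu_i\{a:\delta_i(a,b)\le r\}\ge\eps\big\}.$$
This is positive because $\mu_i$ has no atoms. It satisfies
$|\rho_i(b)-\rho_i(b')|\le\delta_i(b,b')$, so it has a positive
minimum on $\AAA_i$. Since $\AAA_i$ is compact and $\rho_i(b)$ is
minimal, there is a label $c_i(b)$ with
$\delta_i(c_i(b),b)=\rho_i(b)$.

Define a Borel weight $k_i(a,b)$ as follows. It is $1$ where
$\delta_i(a,b)<\rho_i(b)$, and $0$ where $\delta_i(a,b)>\rho_i(b)$.
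Where $\delta_i(a,b)=\rho_i(b)$, it is the smallest number in $[0,1]$,
depending only on $b$, for which
\begin{equation}\label{eqmass}
 \int_{\AAA_i}k_i(a,b)\,d\mu_i(a)=\eps.
\end{equation}
On $P^i_b\cap U_i$, the truncated primitive is
\begin{equation}\label{eqalpha}
 \alpha_i=\int_{\AAA_i}\big(1-k_i(a,b)\big)\,
 \theta^i_a\big|_{P^i_b}\,d\mu_i(a).
\end{equation}
Only labels with $\delta_i(a,b)\ge\min\rho_i$ contribute. For these,
$|f^i_a-f^i_b|$ has a positive lower bound on $\overline D_1$, by
compactness. So $\alpha_i$ is a Borel $1$-form along the leaves in
$\Lambda\cap U_i$, bounded by a constant depending on $\eps$, and it
is smooth and closed on each plaque. Put $\alpha_0=0$, and define,
along the leaves in $\Lambda\cap U_i\cap U_j$,
\begin{equation}\label{eqE}
 E_{ij}=B_{ij}-\alpha_i+\alpha_j.
\end{equation}

\begin{lem}\label{lemkey}
Let $i\ge1$ and $j\ge0$. Every $p\in\Lambda\cap U_i\cap U_j$ has a
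neighborhood $W$ such that, for all $b\in\AAA_i$,
$$\int_{P^i_b\cap W}|E_{ij}|\le C\eps.$$
The integral is with respect to area, and $W$ and $C$ are independent
of $b$ and $\eps$.
\end{lem}

\begin{proof}
If $j=0$, take $W$ relatively compact in $U_i\cap U_0$. The forms
$\theta^i_a$, $a\in\supp\mu_i$, are uniformly bounded on $W$, so
$E_{i0}=\int k_i\theta^i_a\,d\mu_i$ is $O(\eps)$ by (\ref{eqmass}).

Now let $j\ge1$, and take $W$, $\NNN$, $C_0$ from Lemma
\ref{lemoverlap}. Enlarge $C_0$ so that it bounds all the functions
$|F^l_a|$ and exceeds the constant in part (1) of Corollary
\ref{corthree} for both boxes. We may assume $P=P^i_b\cap W$ is not
empty, so that $b\in\NNN$. From here on all forms are restricted to
$P$, and $b$ is dropped from the notation.

For $a\in\NNN\setminus\{b\}$,
$$(\theta^i_a-\theta^j_a)-(1-k_i)\theta^i_a+(1-k_j)\theta^j_a
=(k_i-k_j)\theta^i_a+k_j(\theta^i_a-\theta^j_a).$$
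The last term contributes $O(\eps)$ to $E_{ij}$, by Lemma
\ref{lemoverlap} and (\ref{eqmass}). So do the labels outside $\NNN$,
whose contributions are $\pm\int k_l\theta^l_a\,d\mu_l$. Thus
(\ref{eqB}) and (\ref{eqalpha}) give, pointwise on $P$,
$$E_{ij}=I+O(\eps),\qquad I=\int_{\NNN}(k_i-k_j)\,\theta^i_a\,d\mu(a).$$

For $l\in\{i,j\}$, let $r_l$ be the positive function $|F^l_{c_l}|$ on
$P$. Part (1) of Corollary \ref{corthree} shows that, for
$a\in\AAA_l$ and at every point of $P$,
\begin{equation}\label{eqround}
 k_l(a)>0\ \Rightarrow\ |F^l_a|\le C_0r_l,\qquad
 k_l(a)<1\ \Rightarrow\ |F^l_a|\ge C_0^{-1}r_l.
\end{equation}

First suppose that $r_j<C_0^{-3}r_i$ at some point of $P$. If
$k_j(a)>0$, then at that point
$|F^j_a|<C_0^{-2}r_i\le C_0^{-1}$, so $a\in\NNN$. It follows that
$|F^i_a|<C_0^{-1}r_i$, so $k_i(a)=1$. Hence $k_j\le k_i$ on $\NNN$,
while
$$\int_{\NNN}k_j\,d\mu=\eps\ge\int_{\NNN}k_i\,d\mu.$$
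The two weights therefore agree almost everywhere on $\NNN$, and
$I=0$. The same argument applies with $i$ and $j$ exchanged.

In the remaining case, $C_0^{-3}\le r_i/r_j\le C_0^3$ everywhere on
$P$. If $a\in\NNN$ and $k_i(a)\ne k_j(a)$, then one of these two
numbers is positive and the other is less than $1$. By (\ref{eqround})
and Lemma \ref{lemoverlap},
\begin{equation}\label{eqshell}
 C_0^{-5}\le|F^i_a/F^i_{c_i}|\le C_0^5\quad\text{on }P.
\end{equation}
Write
\begin{equation}\label{eqI}
 I=\int_{\NNN}(k_i-k_j)(\theta^i_a-\theta^i_{c_i})\,d\mu(a)
 +\theta^i_{c_i}\int_{\NNN}(k_i-k_j)\,d\mu.
\end{equation}
By (\ref{eqshell}) and part (2) of Corollary \ref{corthree}, the first
term has $L^1(P)$ norm at most
$C\int_{\NNN}|k_i-k_j|\,d\mu\le2C\eps$.

The integral in the second term has absolute value at most $\eps$. By
(\ref{eqmass}), it is zero unless $k_l(a)>0$ for some $l$ and some
$a\in\AAA_l\setminus\NNN$. If that happens, then (\ref{eqround}) and
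part (3) of Lemma \ref{lemoverlap} give $r_l\ge C_0^{-2}$ on $P$. So
$r_i\ge C_0^{-5}$, and $|\theta^i_{c_i}|\le C$ on $P$. In either case
the second term of (\ref{eqI}) is $O(\eps)$.
\end{proof}

\begin{thm}\label{thmmain}
Let $\Lambda$ be a lamination by $J$-holomorphic curves in a closed
$4$-manifold $M$ with a smooth almost complex structure $J$. If $S$
and $T$ are foliation cycles of $\Lambda$, and $T$ is diffuse, then
$\{S\}\cdot\{T\}=0$. In particular, $\{T\}\cdot\{T\}=0$.
\end{thm}

\begin{proof}
We may assume $T\ne0$. Substituting (\ref{eqE}) into (\ref{eqTheta})
gives this identity of bounded Borel forms along the leaves:
\begin{equation}\label{eqsplit}
 \Theta=-\sum_jd\chi_j\wedge\alpha_j
 +\sum_{i,j}\chi_i\,d\chi_j\wedge E_{ij}.
\end{equation}
Let $\nu_j$ be the measure on $\AAA_j$ that defines $S$, for $j\ge1$.
On each graph $P^j_b$, the form $\chi_j\alpha_j$ is smooth and
compactly supported, with differential $d\chi_j\wedge\alpha_j$. By
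Green's Theorem,
$$\langle S,d\chi_j\wedge\alpha_j\rangle
=\int_{\AAA_j}\Big(\int_{P^j_b}d(\chi_j\alpha_j)\Big)d\nu_j(b)=0.$$
The size of $\alpha_j$, which may blow up as $\eps\to0$, plays no role
here.

For the second sum in (\ref{eqsplit}), note that $E_{00}=0$ and
$E_{0j}=-E_{j0}$. For the other pairs $(i,j)$, cover the compact set
$\Lambda\cap\supp\chi_i\cap\supp\chi_j$ by finitely many of the
neighborhoods in Lemma \ref{lemkey}, and integrate its estimate with
respect to $\nu_i$. With (\ref{eqpair}), this gives
$$|\{S\}\cdot\{T\}|=|\langle S,\Theta\rangle|\le C\eps,$$
where $C$ does not depend on $\eps$. Let $\eps\to0$.
\end{proof}

If an invariant measure has an atom, then the corresponding leaf meets
each box in finitely many graphs, and so it is compact. Every
foliation cycle therefore has a decomposition, convergent in mass,
\begin{equation}\label{eqdec}
 T=T_d+\sum_\Gamma t_\Gamma[\Gamma].
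\end{equation}
Here $T_d$ is a diffuse foliation cycle, $\Gamma$ runs over the
compact leaves, and at most countably many $t_\Gamma\ge0$ are
non-zero.

\begin{cor}
For any two foliation cycles $S=S_d+\sum s_\Gamma[\Gamma]$ and
$T=T_d+\sum t_\Gamma[\Gamma]$ of $\Lambda$,
$$\{S\}\cdot\{T\}=\sum_\Gamma s_\Gamma t_\Gamma\,(\Gamma\cdot\Gamma).$$
\end{cor}

\begin{proof}
The terms involving $S_d$ or $T_d$ vanish by Theorem \ref{thmmain},
and distinct compact leaves are disjoint.
\end{proof}

\begin{rem}\label{remhist}
The vanishing of such products was proved by Hurder and Mitsumatsu
\cite{hm} for $C^1$ foliations. Forn\ae ss and Sibony \cite{fs}
treated laminations of $\cp^2$ with Lipschitz holonomy or with a
condition of finite transverse energy, and they allowed harmonic
currents as well as closed ones. Kaufmann \cite{k} treated
transversally Lipschitz laminations, of any codimension, in compact
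K\"ahler manifolds. When the local potentials of $T$ are integrable
with respect to $T$, the vanishing follows from Dujardin's geometric
description of the wedge product \cite{d1}. The local model in Example
\ref{exmass} satisfies none of these hypotheses. A radius defined by
prescribing the mass of a disk, like $\rho_i$, was used in a different
setting by Christ \cite{ch}, for weighted $\bar\partial$ estimates.
The truncation (\ref{eqalpha}) is also related to Kiselman's
attenuation of plurisubharmonic singularities \cite{ki}.
\end{rem}

In the integrable case, the dimension of the leaves does not matter.
Laminations by complex hypersurfaces and their foliation cycles are
defined as above, with balls in place of disks.

\begin{thm}\label{thmhigher}
Let $S$ and $T$ be foliation cycles of a lamination by complex
hypersurfaces in a compact complex manifold $M$ of dimension $n\ge2$.
If $T$ is diffuse, then $\{S\}\smile\{T\}=0$ in $H^4(M,\mathbb R)$.
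\end{thm}

\begin{proof}
Use boxes with holomorphic coordinates $(\zeta,w)$, where $D_1$ and
$D_2$ are now balls in $\co^{n-1}$. For distinct labels, the ratios
$(f_a-f_b)/(f_c-f_b)$ are holomorphic and omit $0$ and $1$. Schottky's
Theorem on complex lines through the origin, followed by Cauchy's
estimates, gives both conclusions of Corollary \ref{corthree}. The
Proofs of Lemmas \ref{lemoverlap}, \ref{lemcont} and \ref{lemkey} make
no other use of the dimension of $w$. Multiply (\ref{eqsplit}) by a
smooth closed $(2n-4)$-form $\gamma$ and integrate against $S$. The
forms $d(\chi_j\alpha_j\wedge\gamma)$ have integral zero on each
plaque, so $|\langle S,\Theta\wedge\gamma\rangle|\le C\eps$. Let
$\eps\to0$ and apply Poincar\'e duality.
\end{proof}

The argument depends on dividing one difference $f_a-f_b$ by another,
and we make no claim about higher complex codimension.

\section{An application to the projective plane}\label{sec5}

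An almost complex structure is \emph{tame} if some symplectic form
$\omega$ is positive on all of its complex lines. The standard
structure of $\cp^2$ is an example.

\begin{thm}\label{thmplane}
Let $J$ be a smooth, tame almost complex structure on $\cp^2$. Every
non-zero foliation cycle of a lamination by $J$-holomorphic curves is
a positive multiple of the current of integration over one compact
leaf.
\end{thm}

\begin{proof}
Decompose $T$ as in (\ref{eqdec}). The space $H^2(\cp^2,\mathbb R)$ is
one-dimensional, and the product of two non-zero classes is non-zero.
So Theorem \ref{thmmain} gives $\{T_d\}=0$. Then
$\langle T_d,\omega\rangle=0$, which forces $T_d=0$. Every compact
leaf has positive $\omega$-area, and so has a non-zero class. Two
distinct compact leaves would therefore intersect, which is
impossible.
\end{proof}

On a complex surface, a current $T$ is \emph{uniformly laminar}
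(\cite{bls}, \cite{d1}) if each point of its support lies in a
coordinate bidisk where $T=\int[P_a]\,d\mu(a)$, for a positive measure
$\mu$ on a family of disjoint holomorphic graphs. The following
Corollary answers Question 1.4 of \cite{d2}.

\begin{cor}\label{cordujardin}
Every non-zero closed uniformly laminar current on $\cp^2$ is a
multiple of the current of integration over a smooth algebraic curve.
In particular, none is diffuse.
\end{cor}

\begin{proof}
By Theorem \ref{thmplane} and Chow's Theorem, it is enough to recall
why such a current $T$ is a foliation cycle. In each bidisk, replace
the family of graphs by the support of $\mu$ in the topology of
locally uniform convergence. By the Theorems of Montel and Hurwitz,
these graphs are still disjoint, they vary continuously with
$f_a(0)$, and they fill out $\supp T$. Where two bidisks overlap, the
tangent lines of the two families agree almost everywhere for the mass
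measure of $T$, and so everywhere on $\supp T$ by continuity. The
Schwarz Lemma for the punctured disk gives, locally,
$$|f_a'-f_b'|\le C|f_a-f_b|\log\big(C/|f_a-f_b|\big).$$
By Osgood's uniqueness criterion, a connected curve in $\supp T$ that
is everywhere tangent to one family stays in a single graph of that
family. So the two families coincide locally, and $\supp T$ is a
lamination. The measures $\mu$ are determined by $T$, so they form an
invariant measure.
\end{proof}

We do not address the existence of laminations that have no invariant
measure; Deroin \cite{de} has constructed laminations of $\cp^2$ for
Lipschitz almost complex structures near the standard one. However,
Theorem \ref{thmplane} restricts the geometry of every lamination of
$\cp^2$. Parts (1) and (2) below were proved by Camacho, Lins Neto and
Sad \cite{cls} for minimal sets of holomorphic foliations.

\begin{cor}
Let $\Lambda\subseteq\cp^2$ be a lamination by holomorphic curves with
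no compact leaf. Then:
\begin{enumerate}
\item $\Lambda$ has no non-zero invariant measure.
\item The universal cover of every leaf is biholomorphic to the disk.
\item $\Lambda$ is not pluripolar.
\end{enumerate}
\end{cor}

\begin{proof}
Part (1) is immediate from Theorem \ref{thmplane}. A leaf covered by
$\co$ would produce a non-zero invariant measure by Ahlfors'
construction (\cite{ca}), and a leaf covered by the sphere is compact.
This proves (2).

For (3), we use two results from \cite{fs}. First, $\Lambda$ carries a
non-zero positive $\partial\bar\partial$-closed current $T$, locally
of the form $\int h_a[P_a]\,d\mu(a)$ with $h_a$ positive and harmonic.
Second, such a current can be written
$T=c\omega+\partial R+\overline{\partial R}$, where $\omega$ is the
Fubini-Study form and $R$ is a $(0,1)$-current with
$\bar\partial R\in L^2$.

Since $\bar\partial T=-\partial\bar\partial R$, the conjugate of
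$\bar\partial R$ is a square integrable holomorphic $2$-form on
$\cp^2\setminus\Lambda$. Closed pluripolar sets have measure zero and
are removable for square integrable holomorphic functions
(\cite{sic}). So if $\Lambda$ were pluripolar, this form would be
holomorphic on $\cp^2$, and hence zero. Then $T$ would be closed, that
is, $\int dh_a\wedge[P_a]\,d\mu(a)=0$. As the plaques are disjoint,
almost every $h_a$ would be constant. This would make $T$ a foliation
cycle, contradicting (1).
\end{proof}

\end{document}
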